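# The De Giorgi and Gibbons problems for the phase-separation system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the De Giorgi-type question and the Gibbons-type conjecture of Berestycki, Lin, Wei and Zhao for the system $\Delta u=uv^2$, $\Delta v=u^2v$. All monotone entire solutions in $\mathbb R^N$ are one-dimensional if and only if $N\le2$. The Gibbons-type conjecture fails in every dimension $N\geq 2$, but holds below double exponential growth, and this threshold is sharp. We also construct a solution asymptotic to any given nonconstant harmonic polynomial.

## 1. Introduction

Consider
$$\Delta u=uv^2,\qquad \Delta v=u^2v,\qquad u,v>0\quad\text{in }\mathbb R^N. \tag{1}$$
A solution is *one-dimensional* if it depends only on $\nu\cdot x$ for some vector $\nu$. It is *monotone* if $\partial_Nu>0>\partial_Nv$. Two problems go back to Berestycki, Lin, Wei and Zhao [BLWZ].

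**De Giorgi problem** (also Open Problem 1 of [BTWW]). In which dimensions is every monotone solution one-dimensional?

**Gibbons conjecture** ([BLWZ, Section 7]; see [FS]). A solution is one-dimensional if, uniformly in $x'\in\mathbb R^{N-1}$,
$$(u,v)\to(+\infty,0)\ \text{ as }x_N\to+\infty,\qquad (u,v)\to(0,+\infty)\ \text{ as }x_N\to-\infty. \tag{2}$$

### Previous results

To my knowledge, the best earlier results all assume a growth bound, and no counterexample to either statement was known.

- For $N=2$, monotone solutions are one-dimensional if they have linear growth [BLWZ] or, more generally, polynomial growth (Farina [F]).
- For every $N$, solutions of linear growth are one-dimensional (Wang [W1, W2]).
- For every $N$, the Gibbons conjecture holds for solutions of polynomial growth (Farina and Soave [FS]).

Blow-down limits of solutions of polynomial growth have the form $(P^+,P^-)$, with $P$ a homogeneous harmonic polynomial [BTWW]. Solutions modelled on certain symmetric polynomials were constructed in [BTWW, SZ3]. Soave and Zilio [SZ1] constructed solutions modelled on $\cosh x\sin y$ and $e^x\sin y$.

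### New results

For a function $h$, write
$$\operatorname{err}(h)=|u-h^+|+|v-h^-|,\qquad\text{and set}\quad M(r)=3+\sup_{B_r}(u+v).$$

**Theorem A.**

1. Every monotone solution of (1) in $\mathbb R^2$ is one-dimensional. No growth assumption is needed.
2. For every $N\ge3$ there is a monotone solution with
$$\operatorname{err}(x_1^2-x_2^2+x_N)\le C(1+|x|)^{1/2}\log(2+|x|).$$
It is not one-dimensional. It satisfies (2) locally uniformly in $x'$. It minimizes $\int|\nabla u|^2+|\nabla v|^2+u^2v^2$ under compactly supported perturbations, so it is stable.

**Theorem B.** Let $N\ge2$.

1. A solution satisfying (2) uniformly is one-dimensional if $\liminf_{r\to\infty}r^{-1}\log\log M(r)=0$.
2. For every $\lambda>0$ there is a solution that satisfies (2) uniformly, has $M(r)\le\exp(Ce^{\lambda r})$, and is not one-dimensional.

**Theorem C.** Let $N\geq2$. For every harmonic polynomial $P$ of degree $d\ge1$ there is a solution of (1) with $\operatorname{err}(P)\le C(1+|x|)^{2d/3}$.

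Open Problem 1 of [BTWW] also asks whether stable solutions are one-dimensional. Theorem A gives a negative answer for $N\ge3$. The stable case $N=2$ is not settled here.

### Method

The starting point is the idea of [SZ1], which builds on [BTWW]: model a solution on an entire harmonic function $h$, possibly of super-polynomial growth, by solving Dirichlet problems with data $(h^+,h^-)$ on growing domains. We also use two devices from [SZ1]: the domain-variation identity, and blowing up one family of solutions to obtain a solution with a different harmonic model.

In those papers, symmetry keeps the solutions close to the model. Here this is done by a quantitative harmonic approximation theorem, valid for all solutions and across singular points of the interface.

## 2. Preliminaries

From now on $N\geq2$. We consider nonnegative solutions of
$$\Delta u=\varepsilon^{-4}uv^2,\qquad\Delta v=\varepsilon^{-4}u^2v. \tag{$S_\varepsilon$}$$
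On a connected set, each component is positive or identically zero. The pair $A^{-1}(u,v)(x_0+r\,\cdot)$ solves the system with parameter $\varepsilon(Ar)^{-1/2}$. Put
$$w=u-v,\qquad s=u+v,\qquad \mu=\Delta s=\varepsilon^{-4}uvs.$$
Then $|\Delta w|\le\mu$, and $\operatorname{err}(h)$ is comparable to $|w-h|+\min(u,v)$.

Besides the theorems of [F] and [FS] stated above, we use three known results.

**(K1)** [SZ2] If $s\le M$ in $B_{2r}$, then $|\nabla u|+|\nabla v|\le C_NM/r$ in $B_r$, for every $\varepsilon>0$.

**(K2)** [NTTV, TT, DWZ]; see [W1, Sections 1–2]. A uniformly bounded sequence of solutions in a ball, with $\varepsilon_n\to0$, has a subsequence converging locally uniformly to $(h^+,h^-)$, with $h$ harmonic.

**(K3)** [BTWW, Proposition 5.2] For solutions of (1) and any centre, the quotient
$$\mathcal N(r)=\frac{r\int_{B_r}(|\nabla u|^2+|\nabla v|^2+u^2v^2)}{\int_{\partial B_r}(u^2+v^2)}$$
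is nondecreasing.

Let $T(p)=p\otimes p-\frac12|p|^2I$. Then $\operatorname{div}T(\nabla f)=\Delta f\,\nabla f$, which gives the domain-variation identity
$$\operatorname{div}\big(T(\nabla u)+T(\nabla v)-\tfrac12\varepsilon^{-4}u^2v^2I\big)=0. \tag{3}$$
Comparison with a multiple of $\sum_i\cosh(tx_i)$ gives
$$0\le f\le A,\quad \Delta f\ge t^2f\ \text{ in }B_r\quad\Longrightarrow\quad f(0)\le2NAe^{-tr/\sqrt N}. \tag{4}$$

**Lemma 1.** Suppose $\varepsilon\le1$ and $|\nabla u|+|\nabla v|\le L$ in $B_4$. Then, with constants depending on $N$ and $L$,
$$\min(u,v)\le C\varepsilon e^{-cs/\varepsilon},\qquad \mu\le C\varepsilon^{-1}e^{-cs/\varepsilon}\qquad\text{in }B_3,$$
$$\int_{B_3}\mu\le C,\qquad\int_{B_3}\big(\varepsilon^{-4}u^2v^2+|\nabla u||\nabla v|\big)\le C\varepsilon.$$

Estimates of this kind appear in [W1, SZ4].

*Proof.* Fix $x\in B_3$. The pair $(U,V)=\varepsilon^{-1}(u,v)(x+\varepsilon\,\cdot)$ solves $(S_1)$ in $B_1$ with the same gradient bound. Assume $t=V(0)\ge U(0)$. If $t\ge2L$, then $V\ge t/2$ and $U\le2t$ in $B_1$, so (4) gives $U(0)\le Ce^{-ct}$. This bound is trivial if $t\le2L$. Both pointwise estimates follow.

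Let $\eta\geq0$ be a cutoff in $B_4$ equal to $1$ on $B_3$. Then $\int\eta\mu=-\int\nabla\eta\cdot\nabla s\le C$. Also $\varepsilon^{-4}u^2v^2\le\min(u,v)\,\mu\le C\varepsilon\mu$ in $B_3$.

Harnack's inequality and the gradient estimate, on a ball of radius $(1+L+V(0))^{-1}$, give $|\nabla U|\le C(1+V)U$ at $0$. The same holds with $U,V$ exchanged. Since $\min(U,V)(0)\le C$, we get $|\nabla u||\nabla v|\le C\varepsilon\mu$ where $s\ge\varepsilon$.

Finally, testing $\Delta u\ge0$ with $\eta\min(u,\varepsilon)$ gives $\int_{B_3\cap\{u<\varepsilon\}}|\nabla u|^2\le C\varepsilon$, and likewise for $v$. This handles the set $\{s<\varepsilon\}$. ∎

## 3. Harmonic approximation

For a ball $B$, define
$$D(B)=\sup\Big\{\Big|\int\zeta\,\Delta w\Big|:\ \zeta\text{ Lipschitz},\ \zeta=0\text{ outside }B,\ |\nabla\zeta|\le1\Big\}.$$

**Lemma 2.** Suppose $|\nabla u|+|\nabla v|\le L$ in $B_{4r}$. For every $\tau>0$,
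$$D(B_r)\le\tau r^N+C(\tau,L,N)\,\varepsilon\int_{B_r}\mu.$$

*Proof.* Scale to $r=1$, with $A=r$. Since $D(B_1)\le\int_{B_1}\mu$, it suffices to show that $D(B_1)\to0$ along any sequence of solutions with $\varepsilon_n\to0$.

If $s_n(0)\to\infty$, then $\mu_n\to0$ uniformly in $B_1$ by Lemma 1. If $s_n(0)$ is bounded, (K2) gives $w_n\to h$ along a subsequence. For a cutoff $\eta$ in $B_3$,
$$\int\eta|\nabla(w_n-h)|^2=-\int\eta(w_n-h)\Delta w_n+\tfrac12\int(w_n-h)^2\Delta\eta\to0.$$
As $D(B_1)\le\int_{B_1}|\nabla(w_n-h)|$, the claim follows. ∎

**Proposition 3.** If $(u,v)$ solves $(S_\varepsilon)$ in $B_8$ and $s\le1$, then $D(B_1)\le C_N\varepsilon$.

*Proof.* Let $K(t)$ be the supremum of $D(B_1)/\varepsilon$ over all such solutions with $\varepsilon\ge t$. It is finite, because $D(B_1)\le C$ by (K1). Suppose $K$ is unbounded. Then there are solutions for which $D_n:=D_n(B_1)$ satisfies
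$$\varepsilon_n\to0,\qquad\varepsilon_n=o(D_n),\qquad K(\varepsilon_n)\varepsilon_n\le2D_n.$$
If $s_n\le m\le1$ on $B_{8r}(x)\subset B_8$, the rescaled solution has parameter $\varepsilon_n(mr)^{-1/2}\ge\varepsilon_n$. Hence
$$D_n(B_r(x))\le2D_n\,m^{1/2}r^{N-3/2}. \tag{5}$$
In particular, a partition of unity gives $D_n(B_3)\le CD_n$.

By (K2), we may assume $(u_n,v_n)\to(h^+,h^-)$. If $h\equiv0$, then (5) with $m\to0$ and a partition of unity give $D_n=o(D_n)$, which is impossible. So $h\not\equiv0$.

Let $H_n$ be harmonic in $B_3$ with boundary values $w_n$, and put $f_n=w_n-H_n$. Then $\|f_n\|_\infty\to0$ and $H_n\to h$ in $C^2_{\rm loc}(B_3)$. We now drop the index $n$, except on $D_n$.

**Step 1: $\int_{B_{3/2}}|\nabla f|^2=o(D_n)$.**

Solve $-\Delta\phi=f$ in $B_3$ with zero boundary values. Since $|\nabla\phi|\le C\|f\|_\infty$,
$$\int_{B_3}f^2=-\int\phi\,\Delta w=o(D_n).$$
Take a cutoff $\eta$ in $B_2$ equal to $1$ on $B_{3/2}$. Put $F=\eta^2f$ and $J=\int|\nabla(\eta f)|^2$. Then $|\nabla F|\le C$ and
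$$J=-\int F\Delta w+o(D_n),\qquad\int|\nabla F|^2\le2J+o(D_n). \tag{6}$$
In particular $J\to0$, because $\int_{B_3}\mu\le C$.

We use Lipschitz truncation [AF]. Fix $\lambda\in(0,1)$, and let $O$ be the open set where the Hardy–Littlewood maximal function of $|\nabla F|$ exceeds $\lambda$. Then $|O|\le C\lambda^{-2}\int|\nabla F|^2$, and $F$ is $C\lambda$-Lipschitz outside $O$. For large $n$ we have $O\subset B_{5/2}$, since $\int|\nabla F|\to0$.

Take a Whitney cover of $O$ by balls $B^i$ of radii $r_i$, with bounded overlap and $4B^i\subset O$. Let $\chi_i$ be the associated partition of unity. Choose $y_i\notin O$ within distance $Cr_i$ of $B^i$, and set $b_i=\chi_i(F-F(y_i))$. Then $|\nabla b_i|\le C$.

The function $F-\sum b_i$ is the Whitney extension of $F|_{O^c}$. It is therefore $C\lambda$-Lipschitz, and it vanishes outside $B_{5/2}$. Applying Lemma 2 to each $B^i$ gives
$$\Big|\int F\Delta w\Big|\le C\lambda D_n+C\sum_iD(B^i)\le C\lambda D_n+C\tau\lambda^{-2}\int|\nabla F|^2+C_\tau\varepsilon.$$
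Choose $\tau=c\lambda^2$ with $c$ small. By (6), $J\le C\lambda D_n+o(D_n)$, with $C$ independent of $\lambda$. This proves Step 1.

**Step 2: regular points.** Let $Z=\{x\in\overline B_1:h(x)=0,\ \nabla h(x)=0\}$. We claim that each $x\in\overline B_1\setminus Z$ is the centre of a ball $B$ with $D_n(B)=o(D_n)$.

If $h(x)\ne0$, this follows from the exponential bound on $\mu$ in Lemma 1.

Otherwise choose $B\subset B_{3/2}$ on which $|\nabla h|\ge c>0$. For $\zeta$ admissible in the definition of $D(B)$, put $X=\zeta\nabla H/|\nabla H|^2$. Then $|\nabla X|\le C$ for large $n$. Since $\Delta f=\Delta w$,
$$\Delta w\,\nabla H=\operatorname{div}\big(T(\nabla w)-T(\nabla f)\big).$$
Therefore
$$\int\zeta\Delta w=-\int T(\nabla w):\nabla X+\int T(\nabla f):\nabla X.$$
We have $|T(\nabla w)-T(\nabla u)-T(\nabla v)|\le C|\nabla u||\nabla v|$. So the first term is $O(\varepsilon)$ by (3) and Lemma 1. The second is $o(D_n)$ by Step 1.

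**Step 3: singular points.** The set $Z$ lies in a countable union of $(N-2)$-dimensional submanifolds. Indeed, at a zero of order $k\ge2$, some derivative of $h$ of order $k-2$ has zero gradient and nonzero Hessian. That Hessian is traceless, so it has rank at least two.

Given $\delta>0$, we can therefore cover $Z$ by finitely many balls $B_{r_i}(x_i)$, with $x_i\in Z$, $\frac14\ge r_1\ge r_2\ge\cdots$, and $\sum r_i^{N-3/2}\le\delta$.

Let $\theta_i$ be $r_i^{-1}$-Lipschitz cutoffs, equal to $1$ on $B_{r_i}(x_i)$ and $0$ outside $B_{2r_i}(x_i)$. In the spirit of [HP], set $\theta_0=0$ and $\psi_i=\max_{j\le i}\theta_j-\max_{j<i}\theta_j$. Then $\psi_i$ vanishes outside $B_{2r_i}(x_i)$, and $|\nabla\psi_i|\le2/r_i$.

For large $n$ we have $s\le C_Nr_i^2$ on $B_{16r_i}(x_i)$. If $\zeta$ is admissible for $D(B_1)$, then (5) gives
$$\sum_i\Big|\int\zeta\psi_i\Delta w\Big|\le C_ND_n\sum_ir_i^{N-3/2}\le C_N\delta D_n.$$
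The remainder $\zeta(1-\sum\psi_i)$ is supported in a fixed compact subset of $\overline B_1\setminus Z$. By Step 2 it contributes $o(D_n)$, uniformly in $\zeta$. Thus $D_n\le C_N\delta D_n+o(D_n)$, a contradiction for small $\delta$. ∎

**Corollary 4.** Let $(u,v)$ solve $(S_\varepsilon)$ with $s\le M$ in $B_{8r}$. Let $H$ be harmonic in $B_r$ with boundary values $w$, and put $a=\varepsilon(M/r)^{1/2}$. Then
$$D(B_r)\le Car^{N-1},\qquad\int_{B_r}|w-H|\le Car^N,\qquad\sup_{B_{r/2}}\operatorname{err}(H)\le Ca\log(2+Mr\varepsilon^{-2}).$$

*Proof.* Scale to $M=r=1$. The first bound is Proposition 3. For the second, test $\Delta w$ with the solution of $-\Delta\zeta=\operatorname{sign}(w-H)$ vanishing on $\partial B_1$.

For the third we may assume $\varepsilon<1/4$. Let $L=C_N$ be the gradient bound in $B_4$ from (K1). For $x\in B_{1/2}$ and $\rho\le1/4$ we have
$$D(B_\rho(x))\le C\varepsilon\rho^{N-1}.$$
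Indeed, if $s(x)\le2L\rho$, this is the first bound with $M=10L\rho$. Otherwise $s\ge L\rho$ on $B_\rho(x)$, and Lemma 1 gives $\mu\le C\varepsilon\rho^{-2}$ there.

Let $A(\rho)$ be the mean of $w$ on $B_\rho(x)$. Then $A(\rho)-A(\rho/2)=\int\zeta\Delta w$ for a radial $\zeta$ vanishing outside $B_\rho(x)$, with $|\nabla\zeta|\le C\rho^{1-N}$. Hence $|A(\rho)-A(\rho/2)|\le C\varepsilon$.

Also $|A(1/4)-H(x)|\le C\varepsilon$ and $|A(\rho)-w(x)|\le C\rho$. Sum over dyadic scales down to $\varepsilon$, and use $\min(u,v)\le C\varepsilon$. ∎

## 4. The rigidity statements

### Proof of Theorem A(1)

By [F], it suffices to prove polynomial growth. Fix $r\ge1$ and $0<\delta\le1$, and put $a=\delta^{-1/2}M(r+\delta)^{3/4}$.

Let $W$ be the convolution of $w$ with a standard nonnegative radial mollifier of radius $\delta/32$. Corollary 4, applied on balls of radius $\delta/16$, gives
$$\operatorname{err}(W)+\delta^2|\Delta W|\le Ca\quad\text{in }B_{r+\delta/2}.$$
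Also $|W(0)|+|\nabla W(0)|\le C$, independently of $r$ and $\delta$.

The function $g=\partial_2W+i\partial_1W$ satisfies $\operatorname{Re}g\ge0$ and $\bar\partial g=\frac i2\Delta W$. Subtract from $g$ the Cauchy transform of $\bar\partial g$ over $B_{r+\delta/2}$, which is bounded by $Cr\delta^{-2}a$. The result is a holomorphic function $g_0$ with
$$\operatorname{Re}g_0\ge-Cr\delta^{-2}a,\qquad|g_0(0)|\le Cr\delta^{-2}a.$$
The Borel–Carathéodory inequality gives $|\nabla W|\le Cr^2\delta^{-3}a$ in $B_r$. Consequently
$$M(r)\le Cr^3\delta^{-4}M(r+\delta)^{3/4}.$$
Iterate with $\delta=\frac12,\frac14,\dots$. All radii stay below $r+1$, so
$$\log M(r)\le\sum_{k\ge0}(3/4)^k\log(Cr^316^k).$$
Thus $M(r)\le Cr^{12}$. ∎

### Proof of Theorem B(1)

By [FS], it again suffices to prove polynomial growth.

Choose $Y_0>0$ with $u\ge1\ge v$ for $x_N\ge Y_0$, and $v\ge1\ge u$ for $x_N\le-Y_0$. In the upper region, (4) gives $v^2\le C(x_N-Y_0)^{-2}$. So Harnack's inequality for $\Delta u=v^2u$ holds with a uniform constant on the balls $B_{(x_N-Y_0)/4}(x)$.

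Put $Y=Y_0+1$. Any $x$ with $x_N\ge Y$ is joined to $(0,Y)$ by a chain of $O(\log(2+|x|))$ such balls. Arguing in the same way below, we find $p$ such that
$$s\le C(1+|x|)^p\quad\text{for }|x_N|\ge Y.$$

Now let $|x_N|\le Y$. Put $\rho=2Y+2$, and let $I(t)$ be the mean of $u^2+v^2$ on the sphere of radius $t$ about $(x',Y+1)$. Integration by parts gives $2\mathcal N\le tI'/I\le4\mathcal N$. By (K3),
$$\log\frac{I(\rho)}{I(1)}\le4\mathcal N(\rho)\log\rho\le2\log\frac{I(\rho^2)}{I(\rho)}.$$
By subharmonicity, $s(x)^2\le CI(\rho)\le CI(1)^{1/3}I(\rho^2)^{2/3}$. With $K=\rho+\rho^2$ we obtain
$$M(r)\le C(1+r)^pM(r+K)^{2/3}.$$
Iterating,
$$\log M(r)\le C\log(2+r)+(2/3)^n\log M(r+nK).$$
By the growth hypothesis and the monotonicity of $M$, the last term tends to $0$ along a sequence of $n$. ∎

## 5. Proof of Theorem A(2)

We construct the solution for $N=3$. For $N>3$, add variables on which it does not depend.

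**Step 1: a harmonic function in a cylinder.** Write $z=x_1+ix_2$ and put
$$G=-\log|1-z^2|=x_1^2-x_2^2+O(|z|^4),\qquad\Omega=\{|G|<1\}\times\mathbb R.$$
The only critical point of $G$ is $z=0$. The cross-section of $\Omega$ is bounded, smooth and connected.

Let $\Theta$ be the bounded harmonic function in $\Omega$ with boundary values $c_0\tanh x_3$, where $c_0>0$. It is even in $z$ and odd in $x_3$, and $\partial_3\Theta>0$ by the maximum principle. Choose $c_0$ so that $\nabla\Theta(0)=e_3$. For large $R$, set
$$g=G+\Theta/R,\qquad\varepsilon=R^{-3/2},$$
so that $|g-G|\le1/2$. Constants below do not depend on $R$.

**Step 2: barriers.** Choose $k\ge1$ with $k^{-1}\le|\nabla G|\le k$ on $\{\frac12\le|G|\le1\}$. Define
$$Q(t)=2-t\quad(t\le1),\qquad Q(t)=e^{1-t}\quad(t\ge1).$$
Let $P=0$ for $t\le0$. For $t>0$, let $P''=k^2Q^2P$, with $P(0)=0$ and $P'(0+)=k$.

Convexity gives $P\le tP'$, so $(\log P')'\le k^2tQ^2$, which is integrable. Hence $kt\le P\le k't$ on $[0,\infty)$ for some $k'$. Put
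$$\delta=\frac1{2k'},\qquad t_\pm=\frac{\pm G-1+\delta}{\varepsilon},\qquad p_\pm=\varepsilon P(t_\pm),\qquad q_\pm=\varepsilon Q(t_\pm).$$
The function $G$ is harmonic, $t_\pm\ge0$ implies $|G|\ge1/2$, and $P\ge k$ where $Q''\ne0$. Therefore, in distributions,
$$\Delta p_\pm\ge\varepsilon^{-4}p_\pm q_\pm^2,\qquad\Delta q_\pm\le\varepsilon^{-4}q_\pm p_\pm^2. \tag{7}$$
Moreover $p_\pm\le1/2$, $p_\pm=0$ where $\pm G\le1/2$, and $q_\pm\ge1-\delta\mp G$. It follows that $p_+\le q_-$ in $\Omega$, and that $p_\pm\le g^\pm\le q_\mp$ on $\partial\Omega$.

**Step 3: a monotone solution in $\Omega$.** For bounded $f\ge0$, let $\mathcal T_\pm f$ be the bounded solution of
$$\Delta\phi=\varepsilon^{-4}f^2\phi\ \text{ in }\Omega,\qquad\phi=g^\pm\ \text{ on }\partial\Omega.$$
The maximum principle holds for bounded functions in $\Omega$, so these maps reverse order. By (7), $\mathcal T_-$ maps the order interval $[p_+,q_-]$ into $[p_-,q_+]$, and $\mathcal T_+$ maps the second interval into the first.

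Set $u_0=p_+$, $v_j=\mathcal T_-u_j$ and $u_{j+1}=\mathcal T_+v_j$. Then $u_j$ increases with $j$ and $v_j$ decreases. By induction and comparison with translates, each $u_j$ is nondecreasing in $x_3$ and each $v_j$ is nonincreasing.

The limit solves $(S_\varepsilon)$ with data $(g^+,g^-)$, and satisfies
$$\partial_3u\ge0\ge\partial_3v,\qquad s\le3,\qquad u\le q_-,\qquad v\le q_+.$$
The last two bounds show that $\mu$ is exponentially small in $1/\varepsilon$ on $\{|G|\ge1-\delta/2\}$.

Fix $B_{8r_0}\subset\Omega$. Let $\zeta$ be the bounded solution of
$$-\Delta\zeta=\mathbf 1_{B_{r_0}}\operatorname{sign}(w-g),\qquad\zeta|_{\partial\Omega}=0.$$
Since the cross-section is bounded, $|\zeta|+|\nabla\zeta|\le Ce^{-c|x_3|}$. Decompose $\zeta$ by a partition of unity. Near $\partial\Omega$ use the smallness of $\mu$, and elsewhere use Corollary 4 on balls of a fixed radius. This gives
$$\int_{B_{r_0}}|w-g|=-\int_\Omega\zeta\Delta w\le C\varepsilon.$$
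So the harmonic function $H$ of Corollary 4 on $B_{r_0}$ satisfies $|H-g|\le C\varepsilon$ in $B_{r_0/2}$. Hence
$$\operatorname{err}(g)\le C\varepsilon\log(1/\varepsilon)\quad\text{in }B_{r_0/2}.$$

**Step 4: blow-up at the saddle.** Replace $(u,v)$ by $R^2(u,v)(\cdot/R)$, and put $g_R=R^2g(\cdot/R)$. The new pair solves $(S_1)$, and
$$s\le3R^2,\qquad\operatorname{err}(g_R)\le CR^{1/2}\log R\quad\text{in }B_{r_0R/2}. \tag{8}$$
On the axis, $g_R(0,0,t)=t+O(t^2/R)$. By (8), $w$ vanishes at some $x_R=(0,0,t_R)$ with $|t_R|\le R^{3/4}$.

Translate the solution so that $w(0)=0$, and put $h_R=g_R(x_R+\cdot)-g_R(x_R)$. Then $\nabla h_R(0)\to e_3$ and $D^2h_R=D^2G(\cdot/R)+O(1/R)$. Thus $|h_R|\le C(1+|x|)^2$ in $B_{r_0R/4}$, and
$$h_R\to h:=x_1^2-x_2^2+x_3\quad\text{locally uniformly.}$$

Let $J$ be the largest integer with $2^{J+4}\le r_0R/4$. Set
$$\Lambda=1+\max_{0\le j\le J+4}4^{-j}\sup_{B_{2^j}}s,\qquad a_j=\Lambda^{3/4}(j+1)2^{j/2}.$$
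For $j<J$, Corollary 4 gives harmonic functions $H_j$ with $\operatorname{err}(H_j)\le Ca_j$ in $B_{2^j}$. By (8), the same holds for $j=J$ with $H_J=g_R(x_R+\cdot)$.

A harmonic function $\phi$ in $B_\rho$ satisfies $|\phi(x)-\phi(0)|\le C|x|\rho^{-1}\sup|\phi|$. Apply this to each difference in
$$w-H_J=(w-H_l)+\sum_{j=l}^{J-1}(H_j-H_{j+1}).$$
Since $w(0)=0$ and $h_R=H_J-H_J(0)$, we obtain
$$\sup_{B_{2^l}}\operatorname{err}(h_R)\le C\sum_{j=l}^J2^{l-j}a_j\le Ca_l\qquad(0\le l\le J). \tag{9}$$
Using $s\le3R^2$ on the four remaining scales, we get $\Lambda\le C+C\Lambda^{3/4}$. So $\Lambda\le C$.

By elliptic estimates, a subsequence converges in $C^2_{\rm loc}(\mathbb R^3)$ as $R\to\infty$. By (9), the limit satisfies the bound on $\operatorname{err}(h)$ stated in the theorem.

**Step 5: properties of the limit.** Both components are nonzero, hence positive. Since $t^{-2}w(tx)\to x_1^2-x_2^2$ as $t\to\infty$, the solution is not one-dimensional.

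The functions $\phi=\partial_3u\ge0$ and $\psi=-\partial_3v\ge0$ satisfy
$$\Delta\phi=v^2\phi-2uv\psi,\qquad\Delta\psi=u^2\psi-2uv\phi.$$
If either vanishes somewhere, the strong maximum principle and these equations force both to vanish identically. This contradicts $w(0,0,t)/t\to1$. So the solution is monotone.

As $x_3\to+\infty$, the error bound gives $u\to\infty$ locally uniformly in $x'$. By monotonicity $v$ stays bounded, so (4) gives $v\to0$. The limit $x_3\to-\infty$ is symmetric.

Minimality follows by sliding, in any dimension $N\geq3$. Let $(\tilde u,\tilde v)$ be a nonnegative minimizer in a ball $B$ with the boundary values of $(u,v)$. It is a positive solution on $\overline B$. Write $(u^t,v^t)=(u,v)(\cdot+te_N)$. For large $t$, we have $u^t>\tilde u$ and $v^t<\tilde v$ on $\overline B$.

Decrease $t$. A first contact at some $t>0$ cannot occur on $\partial B$, by strict monotonicity. It cannot occur inside either, by the strong maximum principle applied to
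$$\Delta(u^t-\tilde u)\le\tilde v^2(u^t-\tilde u),\qquad\Delta(\tilde v-v^t)\le\tilde u^2(\tilde v-v^t).$$
So $u\ge\tilde u$ and $v\le\tilde v$. Sliding from $t=-\infty$ gives the reverse inequalities. Hence $(u,v)=(\tilde u,\tilde v)$. ∎

## 6. Solutions modelled on a prescribed harmonic function

We first need an estimate up to the boundary.

**Lemma 5.** Let $\Omega=B_R$, $x_0\in\overline\Omega$ and $0<r\le R$. Let $(u,v)\in C(\overline\Omega)^2$ solve $(S_1)$ with boundary data $(g^+,g^-)$, where $g\in C^1(\partial\Omega)$. Suppose that
$$s\le M\ \text{ in }\Omega\cap B_{2r}(x_0),\qquad r|\nabla_\tau g|\le M\ \text{ on }\partial\Omega\cap B_{2r}(x_0).$$
Let $H$ be harmonic in $V=\Omega\cap B_r(x_0)$ with boundary values $w$. Then
$$r^{-N}\int_V\operatorname{err}(H)\le C_NM^{2/3}r^{-1/3}.$$

*Proof.* Scale to $M=r=1$, so that $R\ge1$. For the resulting solution $U=(u,v)$ of $(S_\varepsilon)$ we must prove the bound $C\varepsilon^{2/3}$. We may assume $\varepsilon$ is small.

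Take a cutoff $\eta$ in $B_2(x_0)$ equal to $1$ on $B_1(x_0)$, and set
$$A^2=\int_{\partial\Omega}\eta^4|\partial_\nu U|^2,\qquad \mathcal E=\int_\Omega\eta^2\big(|\nabla U|^2+\varepsilon^{-4}u^2v^2\big).$$
The map $U$ is the Poisson integral of Lipschitz data plus a $C^1(\overline\Omega)$ map. So $\nabla U$ has $L^2$ boundary values, which justifies the following integrations by parts.

Test (3) with $\eta^4x/R$. Since $uv=0$ on $\partial\Omega$, this gives $A^2\le C+C\mathcal E$. Testing the system with $\eta^2U$ gives $\mathcal E\le C+CA$. Hence $A,\mathcal E\le C$. Testing $\Delta s=\mu$ with $\eta^2$ now yields $\int_V\mu\le C$.

Since $\min(u,v)^3\le\varepsilon^4\mu$, we get $\int_V\min(u,v)\le C\varepsilon^{4/3}$.

Next solve $-\Delta\zeta=\operatorname{sign}(w-H)$ in $V$ with zero boundary values, and extend $\zeta$ by zero. Let $d=\min(1,\operatorname{dist}(\cdot,\partial\Omega))$. As $V$ is convex, barriers give $|\nabla\zeta|\le C$ and $|\zeta|\le Cd$.

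Take a Whitney partition of unity $\chi_i$ in $\Omega$, on balls with centres $x_i$ and radii $d(x_i)/10$. Then $|\nabla(\chi_i\zeta)|\le C$. At most $Ct^{1-N}$ balls of radius comparable to $t$ meet $V$. By Corollary 4, each contributes at most $C\varepsilon t^{N-3/2}$ to $\int\zeta\Delta w$.

The balls of radius less than $\delta$ together contribute at most $C\delta\int_V\mu$. Summing over dyadic $t\ge\delta$,
$$\int_V|w-H|=-\int_V\zeta\Delta w\le C(\varepsilon\delta^{-1/2}+\delta).$$
Choose $\delta=\varepsilon^{2/3}$. ∎

The next result reduces existence to a linear estimate.

**Proposition 6.** Let $\rho,m,b$ be positive continuous functions on $\mathbb R^N$, and put $\kappa=m^{2/3}\rho^{-1/3}$. Assume:

- $\rho$ is $\frac1{100}$-Lipschitz, $m\rho\ge c>0$, and $b\le Cm$.
- $m(y)$ and $m(x)$ are uniformly comparable when $|y-x|\le8\rho(x)$.
- There is a linear map $\mathcal G$ from compactly supported $L^\infty$ functions to $C^1(\mathbb R^N)$, with $\Delta\mathcal Gf=f$, such that $|f|\le\kappa\rho^{-2}$ implies $|\mathcal Gf|\le Cb$.

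Then for every entire harmonic function $h$ with $|h|\le Cm$ there is a nonnegative entire solution of $(S_1)$ with
$$s\le Cm,\qquad\operatorname{err}(h)\le C(b+\kappa).$$
If $\rho,m$ are even in $x_N$ and $h$ is odd, it suffices that $\mathcal G$ be defined on odd functions and preserve oddness.

*Proof.* Since $\kappa\le Cm$, interior estimates give $\rho|\nabla h|\le Cm$ and
$$|f|\le\kappa\rho^{-2}\quad\Longrightarrow\quad|\mathcal Gf|+\rho|\nabla\mathcal Gf|\le Cm. \tag{10}$$
Fix a large ball $\Omega=B_R$. Constants depend on $R$ only when written $C_R$.

**Step 1: local harmonic replacement.** Choose a maximal disjoint family of balls $B_{\rho_j/20}(x_j)$, where $x_j\in\overline\Omega$ and $\rho_j=\rho(x_j)$. The balls $B_{\rho_j/8}(x_j)$ cover $\overline\Omega$, and the sets $V_j=\Omega\cap B_{\rho_j}(x_j)$ have bounded overlap.

Take a partition of unity $\chi_j$ on $\overline\Omega$, supported in $B_{\rho_j/4}(x_j)$, with $|\nabla^k\chi_j|\le C\rho_j^{-k}$ for $k\le2$. For $w\in C(\overline\Omega)$, let $H_j$ be harmonic in $V_j$ with boundary values $w$. Define the linear maps
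$$\mathcal Sw=\sum_j\chi_jH_j,\qquad\mathcal Lw=\mathbf 1_\Omega\,\Delta\mathcal Sw.$$
Then $\mathcal Sw=w$ on $\partial\Omega$.

Near a point $x\in\Omega\cap\operatorname{supp}\chi_i$ we have $\mathcal Lw=\sum_j\Delta(\chi_j(H_j-H_i))$. Each relevant difference $H_j-H_i$ is harmonic in $\Omega\cap B_{\rho(x)/2}(x)$ and vanishes on the part of $\partial\Omega$ in that ball. Interior and boundary gradient estimates give
$$\rho(x)^2|\mathcal Lw(x)|\le C\max_{j:\,x\in\operatorname{supp}\chi_j}\rho_j^{-N}\int_{V_j}|w-H_j|. \tag{11}$$
In particular, $\mathcal L:C(\overline\Omega)\to L^\infty$ is bounded.

**Step 2: choice of boundary data.** Let $[\,\cdot\,]_t$ denote truncation to $[-t,t]$, where $t\ge1$. Given nonnegative $u,v\in C(\overline\Omega)$, put
$$g=h+\mathcal G[\mathcal L(u-v)]_t.$$
By (10), $\|g\|_{C^1(\overline\Omega)}\le C_Rt$. Solve the linear problems
$$\Delta\tilde u=v^2\tilde u,\qquad\Delta\tilde v=u^2\tilde v,\qquad(\tilde u,\tilde v)|_{\partial\Omega}=(g^+,g^-).$$
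The map $(u,v)\mapsto(\tilde u,\tilde v)$ is a continuous compact self-map of $\{0\le u,v\le C_Rt\}$. By Schauder's theorem it has a fixed point, which solves $(S_1)$.

At this fixed point, Lemma 5 and (11) give $|\mathcal Lw|\le C_Rt^{2/3}$. So for large $t$ the truncation is inactive. Then $\mathcal Sw$ and $g$ have the same Laplacian and boundary values, and
$$\mathcal Sw=g=h+\mathcal G\mathcal Lw\quad\text{in }\Omega. \tag{12}$$

In the odd case, add the mirror images of the balls and average the partition of unity with its reflection. Then apply Schauder's theorem in the invariant class $v(x',x_N)=u(x',-x_N)$.

**Step 3: bounds independent of $R$.** Put
$$\Lambda=1+\sup_\Omega\frac sm+\sup_{\partial\Omega}\frac{\rho|\nabla_\tau g|}m.$$
Lemma 5 gives $\rho_j^{-N}\int_{V_j}\operatorname{err}(H_j)\le C\Lambda^{2/3}\kappa(x_j)$. By (10)–(12),
$$|g-h|\le C\Lambda^{2/3}b,\qquad|g|+\rho|\nabla g|\le C\Lambda^{2/3}m. \tag{13}$$
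Since $s\le|g|+\sum_j\chi_j|w-H_j|+2\min(u,v)$, it follows that
$$\rho(x)^{-N}\int_{\Omega\cap B_{\rho(x)}(x)}s\le C\Lambda^{2/3}m(x)\qquad(x\in\Omega).$$

On $\partial\Omega$ we have $s=|g|$. So for a suitable $C'$, the function $(s-C'\Lambda^{2/3}m(x))^+$, extended by zero outside $\Omega$, is subharmonic in $B_{\rho(x)}(x)$. The mean value inequality gives $s(x)\le C\Lambda^{2/3}m(x)$. Together with (13), this yields $\Lambda\le C\Lambda^{2/3}$. Hence $\Lambda\le C$.

On any fixed compact set and for large $R$, Corollary 4 now gives
$$|w-\mathcal Sw|+\min(u,v)\le C(m/\rho)^{1/2}\log(2+m\rho)\le C\kappa,$$
with $C$ independent of the compact set. By (12) and (13), $\operatorname{err}(h)\le C(b+\kappa)$ there. Let $R\to\infty$ along a subsequence. ∎

### Proof of Theorem C

Put $\alpha=(4d-1)/6$, which is not an integer, and $n=\lfloor\alpha\rfloor$. Take
$$\rho=\tfrac1{100}(1+|x|),\qquad m=(1+|x|)^d,\qquad b=(1+|x|)^\alpha.$$
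Then $\kappa\le Cb$. Let $\Gamma$ be the fundamental solution of $\Delta$, and let $\Gamma_n(x,y)$ be the Taylor polynomial of degree $n$ of $x\mapsto\Gamma(x-y)$ at $0$. Define
$$\mathcal Gf(x)=\int\big(\Gamma(x-y)-\mathbf 1_{\{|y|>1\}}\Gamma_n(x,y)\big)f(y)\,dy.$$

For $|y|>\max(1,2|x|)$ the kernel is $O(|x|^{n+1}|y|^{1-N-n})$. In the remaining region estimate the terms separately, keeping $\Gamma(x-y)-\Gamma(y)$ together if $N=2$. Since $n<\alpha<n+1$, the bound $|f|\le(1+|y|)^{\alpha-2}$ implies $|\mathcal Gf|\le Cb$.

Apply Proposition 6 with $h=P$, and note that $\alpha<2d/3$. The leading part of $P$ changes sign, so both components are nonzero, hence positive. ∎

## 7. Proof of Theorem B(2)

By adding variables and rescaling to $\lambda(u,v)(\lambda\,\cdot)$, it suffices to treat $N=2$ and $\lambda=1$. Write $z=x+iy$ and $\langle y\rangle=1+|y|$.

**Step 1: an entire function bounded outside a strip.** Such functions are classical, going back to Mittag-Leffler and Malmquist. Let $F(z)=\exp(z+e^z)$. Take a smooth even cutoff $\chi(y)$, equal to $1$ for $|y|\le2$ and $0$ for $|y|\ge\pi$. On $2\le|y|\le\pi$ we have $|F|\le Ce^{-|x|}$. Hence
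$$E=\chi F-\frac1{\pi z}*(F\,\bar\partial\chi)$$
is entire, satisfies $E(\bar z)=\overline{E(z)}$, and obeys
$$|E-\mathbf 1_{\{|y|\le2\}}F|\le\frac{C}{1+|z|}. \tag{14}$$

**Step 2: the weight.** Set $\omega=1$ for $|y|>2$. For $|y|\le2$, set
$$\omega(z)=\max\Big(1,\ \sup_{\sigma\ge0}|F(z-\sigma)|\Big)=\max\Big(1,\ \sup_{0<t\le e^x}te^{t\cos y}\Big).$$
Since $\cos2<-1/e$, we have $\omega=1$ at $|y|=2$. The function $\omega$ is locally Lipschitz, even in $y$ and nonincreasing in $|y|$. Also $\omega(iy)\le e$.

Suppose $\omega(z)>1$, and let $t=e^{x-\sigma}$ be a maximizer. Then $t\ge1/2$, and $t\cos y\ge-1$ with equality if $\sigma>0$. In particular $\omega\ge t/e$. We need three further properties.

*(i) The function $1/\omega$ is Lipschitz.* Almost everywhere on $\{\omega>1\}$,
$$|\nabla\log\omega|=|F'/F|(z-\sigma)\le1+t\le3e\,\omega.$$

*(ii) For a large constant $\omega_0$, the set $\{\omega>\omega_0\}$ is a disjoint union of Borel sets $A_n$, $n\ge0$, such that*
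$$|E(z-n)|\ge c\,\omega(z),\qquad\omega(z)\ge c\,e^{|x-n|}\qquad\text{on }A_n. \tag{15}$$
Indeed, the choice $n=\lceil\sigma\rceil$ gives $|F(z-n)|\ge\omega/e$ and $(2e)^{-1}\le e^{x-n}\le e\omega$. By (14), it satisfies (15). Assign each point to the least $n$ for which (15) holds.

*(iii) We have*
$$\sum_{n\ge0}|E(z-n)|^{14}\le C\omega(z)^{14}\langle y\rangle^{-13}. \tag{16}$$
The errors in (14) contribute at most $C\langle y\rangle^{-13}$. So it suffices to prove $\sum_n|F(z-n)|\le C\omega$ for $|y|\le2$. If $\cos y\ge0$, this sum is at most $2|F(z)|$. If $\cos y<0$, it is at most $C\min(e^x,|\cos y|^{-1})\le C\omega$.

Now take
$$\rho=c_1\langle y\rangle/\omega,\qquad m=\langle y\rangle\,\omega^{16},\qquad b=\langle y\rangle^{1/3}\omega^{14}.$$
By (i), the first two hypotheses of Proposition 6 hold for small $c_1$. Up to constant factors,
$$\kappa=\langle y\rangle^{1/3}\omega^{11},\qquad\kappa\rho^{-2}=\langle y\rangle^{-5/3}\omega^{13}.$$

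**Step 3: the linear operator.** Let $f$ be bounded, compactly supported and odd in $y$. Split it as $f=f_0+f_1$, where $f_0=f\mathbf 1_{\{\omega\le\omega_0\}}$. The constructions below are linear in $f$. For the estimates, assume $|f|\le\kappa\rho^{-2}$.

Let $\phi_0$ be the Newtonian potential of $f_0$. It is odd and tends to zero at infinity. Since $|f_0|\le C|y|^{-5/3}$, comparison with $y^{1/3}$ in the upper half-plane gives $|\phi_0|\le C|y|^{1/3}$.

For $f_1$, define
$$\gamma(z)=\frac1\pi\sum_{n\ge0}\int_{A_n}\Big(\frac{E(z-n)}{E(\xi-n)}\Big)^{14}\frac{f(\xi)}{z-\xi}\,dA(\xi).$$
By (15), only finitely many terms are nonzero. So $\gamma$ is continuous and $\bar\partial\gamma=f_1$. Each $A_n$ lies in the strip $|\operatorname{Im}\xi|\le2$, and on it
$$|f(\xi)|\,|E(\xi-n)|^{-14}\le C/\omega(\xi)\le Ce^{-|\operatorname{Re}\xi-n|}.$$
Thus (16) gives
$$|\gamma|\le C\omega^{14}\langle y\rangle^{-13}.$$

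Because $f_1$ is real, the form $\frac14(\gamma\,dz+\bar\gamma\,d\bar z)$ is closed. Its primitive $\phi_1$ with $\phi_1(0)=0$ is $C^1$ and satisfies $\Delta\phi_1=f_1$.

To estimate $\phi_1(x+iy)$ for $y\ge0$, integrate along $0\to iY\to x+iY\to x+iy$ and let $Y\to+\infty$. The first segment contributes at most $C$, since $\omega\le e$ there. The contribution of the second tends to zero. The third contributes at most $C\omega(x+iy)^{14}$, since $\omega$ is nonincreasing in $|y|$. The case $y<0$ is the same. Hence $|\phi_1|\le C\omega^{14}$.

Therefore
$$\mathcal Gf(z)=\phi_0(z)+\tfrac12\big(\phi_1(z)-\phi_1(\bar z)\big)$$
satisfies the odd version of the last hypothesis of Proposition 6.

**Step 4: the solution.** The harmonic function
$$h=y+\operatorname{Im}(E^{16})$$
is odd in $y$, and $|h|\le Cm$. Proposition 6 gives an entire solution with
$$s\le Cm\le\exp(Ce^{|z|}),\qquad\operatorname{err}(h)\le C\langle y\rangle^{1/3}\omega^{14}. \tag{17}$$

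For $|y|\ge2$ we have $\omega=1$ and $h=y+O(1)$. So
$$|u-y^+|+|v-y^-|\le C|y|^{1/3}\qquad(|y|\ge2),$$
uniformly in $x$. Both components are therefore positive, and $u\to\infty$ uniformly as $y\to+\infty$. Applying (4) on unit balls gives $v\le Cy^{1/3}e^{-cy}$ for large $y$. The case $y\to-\infty$ is symmetric. Thus (2) holds uniformly.

A one-dimensional solution satisfying (2) uniformly must depend only on $y$, since otherwise $u$ would have the same range on every horizontal line. Such a solution is bounded on $|y|\le1$.

For large $x$, however, choose $y\in(0,1)$ with $y+e^x\sin y=\pi/32$. At these points $\omega=|F|\to\infty$ and $\operatorname{Im}(F^{16})=\omega^{16}$. By (14) and (17),
$$u\ge\omega^{16}-C\omega^{15}\longrightarrow\infty.$$
So the solution is not one-dimensional. ∎
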